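\documentclass{llncs}
\usepackage{amsmath}
\usepackage{amssymb}
\spnewtheorem{observation}{Observation}{\bfseries}{\itshape}
\spnewtheorem{clm}{Claim}{\bfseries}{\rmfamily}
\newcommand{\poset}{\mathcal{P}}
\newcommand{\boxi}{\mathrm{box}}

\begin{document}
\title{Boolean Dimension and Excluded Minors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Let $\poset$ be a finite poset. The \emph{Boolean dimension} of $\poset$ is
the least $d$ for which there are $d$ linear orders of its elements such that
the relative positions of $x$ and $y$ in these orders determine whether
$x\le y$ in $\poset$. In 1989, Ne\v{s}et\v{r}il and Pudl\'ak asked whether
planar posets have bounded Boolean dimension.

We prove that, for every $t$, the posets whose cover graphs have no $K_t$ minor
have bounded Boolean dimension. The hypothesis is best possible: a class of
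cover graphs closed under topological minors gives bounded Boolean dimension if
and only if it excludes a minor.

The theorem has the following consequences. (1) The question of
Ne\v{s}et\v{r}il and Pudl\'ak has a positive answer. (2) Digraphs excluding a
fixed minor have reachability labels of $O(\log n)$ bits. (3) For the posets
above, the extended double cover of the comparability graph is a union of
boundedly many graphs of bounded boxicity, although its own boxicity is
unbounded already for planar posets.
\end{abstract}

\section{Introduction}
\subsection{Poset Dimension and Boxicity}
All graphs and posets in this paper are finite. The \emph{dimension}
$\dim(\poset)$ of a poset, defined by Dushnik and Miller \cite{DM}, is the
least number of linear orders whose intersection is $\poset$. The
\emph{boxicity} $\boxi(G)$ is the least $k$ such that $G$ is an intersection
graph of axis-parallel boxes in $\mathbb{R}^k$. Adiga, Bhowmick and Chandran
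\cite{ABC} showed that $\dim(\poset)\le2\boxi(G_\poset)$ whenever $\poset$ is
not a chain, where $G_\poset$ is the comparability graph. They deduced that few
linear orders suffice to describe $\poset$ if $G_\poset$ is planar or has
bounded tree-width.

A poset is usually given by a much smaller graph, its \emph{cover graph}, which
joins $x<y$ when no element lies strictly between them. For cover graphs the
corresponding statements fail. Kelly \cite{Kelly} found planar posets of
path-width at most $3$ that contain arbitrarily large \emph{standard examples},
that is, elements $a_1,\dots,a_n,b_1,\dots,b_n$ whose only comparabilities are
$a_i<b_j$ for $i\ne j$. These force dimension at least $n$. Blake et al.\
\cite{PD1,PD2} recently proved that standard examples are the only obstruction
to small dimension when the cover graph is planar.

\subsection{Boolean Dimension}
A \emph{Boolean realizer} of $\poset$ consists of linear orders
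$\le_1,\dots,\le_d$ of its elements, not necessarily extending $\poset$, and a
Boolean function $\phi$ such that
\[
x\le y\text{ in }\poset\iff\phi([x\le_1y],\dots,[x\le_dy])=1 .
\]
The least possible $d$ is the \emph{Boolean dimension}. It is at most $4$ for
standard examples. Ne\v{s}et\v{r}il and Pudl\'ak \cite{NP} showed that its
maximum over $n$-element posets is $\Theta(\log n)$, and asked whether it is
bounded for planar posets.

M\'esz\'aros, Micek and Trotter \cite{MMT} reduced the question to
$2$-connected cover graphs. Felsner, M\'esz\'aros and Micek \cite{FMM} proved
boundedness for cover graphs of bounded tree-width. Blake, Micek and Trotter
\cite{BMT} proved it for posets with a planar cover graph and a unique minimal
element. The 2026 revision of their paper lists the general planar question as
open. It also lists the related question of improving Thorup's
$O(\log^2n)$-bit reachability labels for planar digraphs \cite{Thorup} to
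$O(\log n)$ bits.

\section{Our Main Results}
We show that excluding any minor from the cover graph is enough.
\begin{theorem}\label{thm:main}
For every $t$ there is a $d$ such that every poset whose cover graph has no
$K_t$ minor has Boolean dimension at most $d$.
\end{theorem}
The proof uses the graph minor structure theorem and gives no useful value of
$d$. A part of a poset attached along a separator may be entered at one vertex
and left at another. We therefore need a stronger statement about the pieces of
the decomposition. Write $u\to v$ if there is a directed path (\emph{dipath}),
possibly of length zero, from $u$ to $v$.

\begin{definition}
A relation $R$ on $V$ is \emph{$d$-simple} if there are a $d$-colouring of $V$
and functions $f_1,\dots,f_d:V\to\mathbb{R}$ such that $R(u,v)$ is determined
by the colours of $u,v$ and the signs of the differences $f_i(u)-f_i(v)$.
\end{definition}
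\begin{definition}
A \emph{linked digraph} is an acyclic digraph with a set of disjoint arcs
$c=(a_c,b_c)$, called \emph{links}, in which each $a_c$ is a source and each
$b_c$ is a sink. Its \emph{link relation} consists of the pairs $(c,c')$ with
$a_c\to b_{c'}$.
\end{definition}
\begin{definition}
A graph is \emph{$k$-almost-embedded} if, after deleting at most $k$
\emph{apices}, it is $G_0\cup G_1$ as follows. The graph $G_0$ is drawn in a
surface of Euler genus at most $k$ with at most $k$ holes. The graph $G_1$ is a
disjoint union of \emph{vortices}, one per hole. If $x_1,\dots,x_n$ are the
vertices on a hole, in order, then its vortex meets $G_0$ in these vertices and
has a path decomposition $X_1,\dots,X_n$ with $x_i\in X_i$ and $|X_i|\le k$.
Ends of links must lie in $G_0$, off the holes. A \emph{disc digraph} is the
acyclic case in which the surface is a disc and there are no apices.
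\end{definition}
\begin{theorem}\label{thm:almost}
For every $k$ there is a $d$ such that every $k$-almost-embedded linked digraph
has a $d$-simple link relation.
\end{theorem}
We prove two special cases first. The second deals with vortices.
\begin{lemma}\label{lem:planar}
Theorem~\ref{thm:almost} holds for planar linked digraphs.
\end{lemma}
\begin{lemma}\label{lem:disc}
Theorem~\ref{thm:almost} holds for linked disc digraphs.
\end{lemma}

Several ingredients come from earlier work. Unfolding, and cutting along few
dipaths, are due to Thorup \cite{Thorup} and to Streib and Trotter \cite{ST}.
Section~\ref{sec:planar} draws on the decomposition into $st$-graphs of Holm,
Rotenberg and Thorup \cite{HRT} and on the leftmost and rightmost paths of
\cite{BMT}. Section~\ref{sec:tame} adapts the delayed decompositions of Bonnet
et al.\ \cite{BBGT}, the merging argument of Guillemot and Marx \cite{GM}, and
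the colouring of cuts used by Davies for circle graphs \cite{Davies}.
Lemma~\ref{lem:subst} is the usual lexicographic construction, as in
\cite{MMT,FMM}.

\subsection{Consequences}
\subsubsection{Planar posets:}
The case $t=5$ answers the question of Ne\v{s}et\v{r}il and Pudl\'ak.

\subsubsection{Reachability labels:}
Contract the strong components of a $K_t$-minor-free digraph. The resulting
poset has a $K_t$-minor-free cover graph. Label each vertex with its positions
in a Boolean realizer and with the truth table of $\phi$. Reachability can then
be read from two labels of $O_t(\log n)$ bits.

\subsubsection{Boxicity of the extended double cover:}
The extended double cover of $G_\poset$, used in \cite{ABC}, joins copies $u_A$
and $v_B$ when $u$ and $v$ are equal or comparable. For Kelly's posets it
contains $K_{n,n}$ minus a perfect matching as an induced subgraph, so its
boxicity is unbounded.

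On the other hand, take a Boolean realizer of size $d$. The pairs $(u_A,v_B)$
with a prescribed outcome in every order form a graph of boxicity at most
$d+2$: use one coordinate of half-lines per order, and two coordinates to make
the sides independent. Thus, under the hypothesis of Theorem~\ref{thm:main},
the extended double cover is a union of at most $2^d$ graphs of boxicity at
most $d+2$.

\section{Notations}
\emph{Bounded} means bounded in terms of $t$ or $k$, and bounded parameters are
omitted. Thus \emph{simple} means $d$-simple for a bounded $d$.

Simple relations are closed under bounded Boolean combinations and under
pulling back by a map. A union of simple relations on disjoint sets is simple,
however many sets there are. To prove that $R$ is simple, it suffices to cover
it by boundedly many simple subrelations.

A relation between $A$ and $B$ is \emph{weakly simple} if it is simple on the
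disjoint union of $A$ and $B$. If $R$ is simple, then $R(p(u),q(v))$ is weakly
simple for all maps $p,q$. A weakly simple relation on $V$ is simple if $V$
splits into boundedly many classes on each of which it is simple.

\subsection{Sparse and Tame Relations}
Let $X,Y$ be linearly ordered. We view $R\subseteq X\times Y$ as a $0$--$1$
matrix, or as a relation on the concatenation $X+Y$. A \emph{$k$-division}
consists of $k$ disjoint row intervals and $k$ disjoint column intervals, which
give $k^2$ \emph{zones}. We call $R$ \emph{$k$-sparse} if every $k$-division
has a zone without a $1$. We call it \emph{$k$-tame} if every $k$-division has
a zone with fewer than $k$ distinct rows and fewer than $k$ distinct columns.
A function is sparse if its graph is, and a reordering is sparse if its rank
function is. We use three published results.
\begin{description}
\item[(T1)] Boundedly many relations on an ordered set are tame if and only if,
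together with the order, they form a structure of bounded twin-width
\cite{TW4}. Hence every relation defined from them, the order and boundedly
many subsets by a first-order formula of bounded length is tame \cite{TW1}.
\item[(T2)] If $R$ is tame, then after a sparse reordering its \emph{corners},
the contiguous $2\times2$ submatrices with odd sum, form a sparse set. This is
the grid theorem of \cite{TW1}, applied to $R$ together with the order.
\item[(T3)] A sparse $n\times n$ matrix has $O(n)$ ones \cite{MT}.
\end{description}
The following facts are used throughout.
\begin{enumerate}
\item[(a)] Sparse relations are tame. A function $f$ is sparse if and only if
its graph is tame, and if and only if $f(u)<f(v)$ is tame. Monotone functions
and noncrossing sets of pairs are sparse. By (T1), sparseness of functions
survives composition, inversion and breaking ties by another sparse function.
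\item[(b)] If $E,f,g$ are sparse, so is $\{(f(x),g(y)):(x,y)\in E\}$. Indeed, a
large division with all zones met yields one met by pairs in distinct rows and
distinct columns, and these pairs form a tame function by (T1).
\item[(c)] Suppose the rows are divided into intervals that span tame
submatrices, and that merging each interval into one row gives a sparse matrix.
Then the matrix is tame, because in a large division violating tameness few row
intervals can lie in the same one of these intervals. In particular, a sparse
set of pairs, ordered lexicographically, has sparse projections.
\item[(d)] Reordering the children of every node of an ordered tree sparsely
gives a sparse reordering of the leaves. Indeed, the local permutations all
avoid some fixed permutation that has no nontrivial intervals, and an
occurrence of it among the leaves would project to the children of one node.
\end{enumerate}
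A relation on an ordered set is \emph{orderly} if it is simple with sparse
functions $f_i$.

\begin{lemma}\label{lem:subst}
Let $V$ be the set of leaves of a rooted tree, and let $h$ be bounded. Group
the leaves below a node $\tau$ by their ancestor $h$ levels below $\tau$, with
shallower leaves as singletons. Suppose that, for every $\tau$, on the pairs
with lowest common ancestor $\tau$ the relation $R$ agrees with a simple
relation on these groups. Then $R$ is simple. If the tree is ordered and the
local relations are orderly, then $R$ is orderly.
\end{lemma}
\begin{proof}
Let $h=1$, and fix an order of the children of each node. Replace each local
function by the two linear orders that break its ties in opposite ways.
Membership in a subset can be read from the fixed order and three more: subset
first, subset last, and subset first but reversed. Include the truth table in
the colours. All local relations are now the same Boolean function of boundedly
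many linear orders. Combine the $i$-th orders of all nodes lexicographically,
and use (d). The diagonal is handled by a colour.

For general $h$, treat each residue of the depth modulo $h$ separately. Keep
only those levels, and add the local test that two groups lie below different
children of $\tau$. \qed
\end{proof}

\subsection{Plane Digraphs}
The \emph{tour} of a rooted plane tree lists the corners met in a walk around
it, together with the ends of any other edges attached there. A vertex is
represented by its first corner.
\begin{observation}\label{obs:tour}
On the tour, the maps from a corner to the first and last corners of its vertex
are sparse, and the ancestor relation is tame. If the tree spans a plane graph,
then the edges of that graph form a sparse relation.
\end{observation}
This holds because the corners of the vertices form a noncrossing partition,
and the non-tree edges form noncrossing pairs.

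Let every vertex of a plane acyclic digraph be reachable from $s$, and fix a
corner of $s$ on the outer face. The \emph{left-first} depth-first search scans
the out-arcs of each vertex clockwise, starting from the parent arc or the
fixed corner. Its tree is $T_L$. The mirror image is $T_R$.

An \emph{$st$-graph} is a plane acyclic digraph with one source and one sink,
both on the outer face. Each inner face is bounded by two dipaths, its
\emph{sides}, which end at its \emph{top}. The trees $T_L$ and $T_R$ consist of
the leftmost and the rightmost in-arcs. We have $u\to v$ exactly when $v$ is
finished no later than $u$ in both searches \cite{Kameda}. Of two incomparable
vertices, one lies to the left of every source--sink dipath through the other.

To \emph{unfold} a connected digraph from $W$, let $H_0$ be the set reachable
from $W$. Let $H_j$ be the closure of $H_{j-1}$ under in-neighbours for odd $j$
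and under out-neighbours for even $j$. The \emph{layers} are $L_0=H_0$ and
$L_j=H_j\setminus H_{j-1}$. Arcs between layers go from an odd layer to an
adjacent even one, so every dipath lies in two consecutive layers. Drawings can
always be made connected by adding alternately oriented paths, which create no
new dipaths between old vertices.

\section{Tame Relations are Simple}\label{sec:tame}
\begin{lemma}\label{lem:tame}
Every tame relation $R$ is orderly. Moreover, if the pairs $(p(c),q(c))$ form a
sparse set, then $R(p(c),q(c'))$ is simple.
\end{lemma}

\begin{clm}\label{clm:cuts}
Let $E$ be a sparse matching on an ordered set. The set can be cut into
singletons, one cut at a time, so that each part is always joined by $E$ to at
most $d$ parts, where $d$ is bounded.
\end{clm}
\begin{proof}
Work backwards from the singletons. Group the current parts into consecutive
pairs. The quotient is sparse, so by (T3) some pair is joined to boundedly many
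groups. Merge that pair. No other part gains a neighbour. \qed
\end{proof}

\begin{clm}\label{clm:compare}
If the pairs $(f(v),g(v))$ form a sparse set, then $f(u)<g(v)$ is simple. If
$f$ and $g$ are sparse functions on an ordered set, then it is orderly.
\end{clm}
\begin{proof}
Identify elements with equal pairs. Shift $g$ slightly down and break ties
lexicographically, so that all the \emph{ends} $f(v),g(v)$ are distinct. Apply
Claim~\ref{clm:cuts}, and let $z(v)$ be the first cut between the ends of $v$.

A cut $z$ already made is \emph{active} in a part if that part contains an end
of some $v$ with $z(v)=z$. Such a cut is the earliest one between the two parts
containing the ends of $v$. Hence at most $d$ cuts are active in a part. Colour
each new cut differently from those active in the part it splits.

Classify $v$ by the colour of $z(v)$ and by whether $f(v)<g(v)$. Between two
classes, use the function equal to $f$ on one and to $g$ on the other. Within a
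class, the answer is constant when $z(u)=z(v)$. Otherwise the intervals spanned
by $u$ and $v$ are nested or disjoint, and the answer follows from comparing
$f(u)$ with $f(v)$ and $g(u)$ with $g(v)$. Finally, within a class the ends
belonging to the various cuts form a noncrossing partition. So the condition
$z(u)=z(v)$ is tested by a sparse function. \qed
\end{proof}

By (b) and Claim~\ref{clm:compare}, the second assertion of
Lemma~\ref{lem:tame} follows from the first. Likewise $R(p(u),q(v))$ is orderly
if $R$ is orderly and $p,q$ are sparse.

\begin{clm}\label{clm:blocks}
Let $\Pi\subseteq X\times Y$ be sparse, and take disjoint column intervals $J$.
Order the points of $\Pi$ in $J$ by row and then by column. Let $x_J$ be the
first of them in a row at least $x$, or $\infty$ if there is none. If each
$R_J$ is orderly, then so is $\{(x,y):y\in J,\ R_J(x_J,y)\text{ for some }J\}$.
\end{clm}
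\begin{proof}
List the points twice, by rows and by columns, and apply Claim~\ref{clm:cuts}
to the matching between the two lists. Regard a row as a position just before
its points in the first list. Say that $J$ \emph{starts} when the second list
is first cut inside $J$ or at its left end.

When $J$ starts, its points lie in at most $2d$ parts of the first list. Let
$S_1(J),S_2(J),\dots$ be their hulls in these parts. Every part of the second
list meets at most two started intervals. So every part of the first list
contains points of at most $2d$ started intervals. We can therefore colour $J$,
when it starts, differently from all started intervals having points in its
parts, using boundedly many colours.

For a fixed colour and a fixed $j$, the hulls $S_j(J)$ are laminar, and a hull
properly inside $S_j(J)$ contains no point of $J$. Place the columns of $J$
just after the first point of $S_j(J)$. This reordering is sparse by (c).
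Lemma~\ref{lem:subst}, applied to the tree of hulls, now handles the pairs with
$x\in S_j(J)$.

If $x$ lies in no hull of $J$, the answer is determined by boundedly many bits
attached to $y$ and by comparing $x$ with the ends of these hulls. The ends are
sparse functions of $y$. \qed
\end{proof}

\subsection{Proof of Lemma~\ref{lem:tame}}
For $\Pi\subseteq X\times Y$, let $N(x,y)$ be the parity of the number of
points in rows before $x$ and columns before $y$. When $\Pi$ is the set of
corners of a matrix, the matrix is the sum modulo $2$ of $N$, a function of $x$
and a function of $y$. By (T2) it suffices to show that $N$ is orderly for
sparse $\Pi$.

Such a set avoids some permutation pattern $\sigma$, where an occurrence must
use distinct rows and distinct columns. We induct on the length of $\sigma$.
Sets lying in one row or one column are trivial, and we may discard empty rows
and columns.

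\paragraph{The tree.}
Its nodes are alternately row intervals and column intervals, and its root is
$X$. The children of a row node $I$ are the maximal intervals of columns all of
whose points lie in $I$. The children of a column node are defined
symmetrically. There is one exception. If the only child of a node would be its
own parent, we use two halves of the parent instead, or no child if the parent
is a single line. Thus grandchildren are disjoint proper subintervals. Attach
each row and each column as a leaf to the smallest node of its kind that
contains it.

For a row node $I$, keep only the points in $I$ and merge each child into one
column. Let $M_I$ be the parity relation of the resulting matrix, with entries
added modulo $2$. We show that $M_I$ is orderly. At the root and in the
exceptional case there are at most two nonzero columns.

Otherwise, after each column, one of the next two has a point of $\Pi$ outside
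$I$. Classify the columns by their index modulo $3$ and by whether that point
lies above or below $I$. Set aside the last two columns and the first column of
each class. What remains of a class avoids $\sigma$ with its first or last row
deleted, since an outside point would complete an occurrence. Parity relations
add, so the induction hypothesis applies. Define $M_J$ symmetrically for column
nodes.

Suppose that the lowest common ancestor of a row $x$ and a column $y$ is a row
node $I$; the other case is symmetric. Let $J$ be the child of $I$ containing
$y$. Split the points into those outside $I$, those in $I$ but not in $J$, and
those in $J$. This gives
\begin{equation}\label{eq:N}
N(x,y)=\varphi(J)+M_I(x,y)+M_J(x,y)
\end{equation}
for some function $\varphi$. For the last term we use that $x$ lies in no child
of $J$. By Claim~\ref{clm:blocks}, $N$ agrees on these pairs with an orderly
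relation.

\paragraph{Combining the nodes.}
Order the leaves depth-first, taking the children of each node in their natural
order and its own leaves last. On the rows of a node $I$, this sorts the
grandchildren by their parents. Choosing a point in each grandchild shows that
this is sparse. By (d), and by symmetry, we obtain a sparse reordering of
$X+Y$.

We apply Lemma~\ref{lem:subst} with $h=4$. For each row node $\kappa$ four
levels below $I$, choose a point $(\hat x_\kappa,\hat y_\kappa)$ in its rows. A
singleton group represents itself, together with a point on its line. Both
coordinates are sparse functions of the group.

Let $P(x)$ be the parity of the number of points before row $x$, and define
$P'(y)$ likewise for columns. Let $x$ and $y$ belong to groups $\kappa$ and
$\kappa'$ below different children of $I$. The points in the rows between $x$
and $\hat x_\kappa$ all lie in one column node that does not contain $y$. A
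similar statement holds for the columns between $y$ and $\hat y_{\kappa'}$.
Hence
\begin{align*}
N(x,y)=N(\hat x_\kappa,\hat y_{\kappa'})
&+[\hat y_\kappa<\hat y_{\kappa'}]\,(P(x)+P(\hat x_\kappa))\\
&+[\hat x_{\kappa'}<\hat x_\kappa]\,(P'(y)+P'(\hat y_{\kappa'})).
\end{align*}
Fix the two parities $P(x)$ and $P'(y)$. By (\ref{eq:N}) and
Claim~\ref{clm:compare}, the right side is an orderly relation on the groups.
Lemma~\ref{lem:subst} completes the induction. \qed

\section{Digraphs in a Disc}\label{sec:disc}
Let $G=G_0\cup G_1$ be a disc digraph. We identify $x_i$ with the
\emph{position} $i$, enumerate each bag, and write $u\to_0v$ for reachability
in $G_0$. A \emph{chord} is a path of $G_0$ whose ends, and no other vertices,
lie on the boundary.

A chord from $i$ to $j$ divides the disc and the bags into two sides. A path
with vertices on both sides meets $X_i\cup X_j$ or uses an edge of $G_0$
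incident with the chord. We use this separation property without further
comment.

\begin{lemma}\label{lem:cross}
There is a bounded $m$ such that $G$ has no $m$ disjoint undirected paths with
ends $s_i,t_i$ at positions $s_1<\dots<s_m<t_1<\dots<t_m$.
\end{lemma}
\begin{proof}
Discard the paths meeting $X_{s_1}\cup X_{s_m}$. Each remaining path contains a
chord from $(s_1,s_m)$ to the rest of the boundary. These chords are disjoint
and hence linearly ordered. Take the middle one, and discard the paths meeting
its two bags. If $m$ is large, a path remains on each side of it. The ends of
these two paths do not alternate, a contradiction. \qed
\end{proof}

\begin{lemma}\label{lem:terminal}
For fixed $\alpha,\beta$, the relation ``the $\alpha$-th vertex of $X_i$
reaches the $\beta$-th vertex of $X_j$'' is tame on the positions.
\end{lemma}
\begin{proof}
Let $Q$ be a dipath, possibly a single vertex. The pairs joined through $Q$ are
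given by $f(i)\le g(j)$. Here $f(i)$ is the first vertex of $Q$ reached, and
$g(j)$ is the last vertex of $Q$ that reaches the target.

Dipaths realizing different values of $f$ are disjoint. Add a new path with one
vertex per position, joined to the $\alpha$-th vertex of that bag. If $f$ were
not sparse, intervals of the new path and of $Q$ would give a large complete
bipartite minor. But the enlarged graph is almost-embeddable with bounded
parameters, so it excludes a minor \cite{JW}. Thus $f$ is sparse, and likewise
$g$. By (T1), the pairs joined through boundedly many given dipaths form a tame
relation.

Now take a very large division violating tameness. We may assume that its row
intervals are disjoint from its column intervals, with one family preceding the
other. It suffices to find a large subdivision in which all connecting dipaths
meet one of boundedly many dipaths.

If a directed chord has many row intervals on one side and many column
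intervals on the other, use that chord and its two bags. Otherwise every
directed chord has a \emph{short} side, containing few intervals of either
kind. Choose one position in the middle of the rows and one in the middle of
the columns. For each, take a directed chord whose short side contains it and
is maximal; a single boundary vertex is allowed as a chord.

The two short sides leave two arcs of the boundary, each containing many
intervals of both kinds. By maximality, no directed chord joins these arcs.
Hence every dipath between them meets one of the two chosen chords or their
four bags. \qed
\end{proof}

\begin{lemma}\label{lem:outer}
Let every vertex of a plane acyclic digraph be reachable from $s$. If $w$ lies
on the outer face and $w\to b$, then $w$ is an ancestor of $b$ in $T_L$ or
$T_R$.
\end{lemma}
\begin{proof}
Otherwise both searches finish $b$ before discovering $w$. Let $o$ be an outer
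corner of $w$. Let $e_L,e_R$ be its parent arcs, and let $e$ be the first arc
of a dipath from $w$ to $b$. Join $o$ to the fixed corner of $s$ through the
outer face. With the $T_L$-path to $w$, this gives a closed curve that has $b$
on its left. By acyclicity $e$ is also on its left, so $o,e_L,e$ occur in
clockwise order. Symmetrically, so do $o,e,e_R$.

Thus $e_R$ lies on the left of the curve. Its tail is not a descendant of $w$,
so the left-first search scanned $e_R$ before $e_L$. This is a contradiction.
\qed
\end{proof}

\subsection{Reachability from the Boundary}\label{sec:rows}
Subdivide the edges of $G_0$ at each boundary vertex, put the new vertices on
the boundary, and move the old vertex into the vortex. Repeat its bag as
needed. Boundary vertices now have degree one in $G_0$. We call them
\emph{ports}. A port is an \emph{entry} if it is a source of $G_0$, and an
\emph{exit} if it is a sink of $G_0$.

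Add a source adjacent to a new first port and a new last port. Join it to the
rest of $G_0$, made connected, by an alternating path of length at least four.
Unfold $G_0$ from this source. Each $H_j$ is connected, so each of its faces
meets the boundary in at most one open \emph{arc}, lying between consecutive
ports of $H_j$. The two bags at the ends of this arc form the \emph{gate} of
the face. The bags within the arc count as lying in the face.

For odd $j$, a dipath can leave a face of $H_j$ only through its gate. For even
$j$, it can enter one only through its gate.

Let $b\in L_i$ be a sink of the original digraph that is not a port. Then $i$
is even. Let $\Psi(b)$ and $\Phi(b)$ be the faces of $H_{i-1}$ and $H_{i-2}$
containing $b$.

\begin{lemma}\label{lem:rows}
The entries can be partitioned into noncrossing groups so that
\[
\{y\text{ an entry}:y\to_0b\}=I(b)\cup\Sigma_L(b)\cup\Sigma_R(b),
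\]
where $I(b)$ is an interval of one group. For $T\in\{L,R\}$, the relation
$y\in\Sigma_T(b)$ is tame with respect to an order $<_T$ of the sinks. This
order sorts them first by the left end of the arc of $\Psi(b)$. The dual
statement holds for sources and exits.
\end{lemma}
\begin{proof}
An entry reaching $b$ lies in $L_{i-1}$ or $L_{i+1}$. Group the entries of
$L_{i-1}$ by their face of $H_{i-2}$. Over all $i$ these groups are
noncrossing. Let $I(b)$ consist of the entries in $L_{i-1}$ that reach $b$.
Dipaths from two of them to $b$ separate every intermediate member of the group
from $H_{i-2}$. That member reaches $H_{i-2}$, so it meets these dipaths and
reaches $b$. Thus $I(b)$ is an interval.

The remaining entries lie in $\Psi=\Psi(b)$. Contract the boundary of $\Psi$ in
$H_{i-1}$ to a source $s$ on the boundary of the disc, and put
$K=L_i\cap\Psi$. Take the trees $T_L,T_R$ of $K+s$. Let $\Sigma_T(b)$ consist
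of the entries of $\Psi$ with a dipath whose first vertex in $K$ is an ancestor
of $b$ in the corresponding tree. By Lemma~\ref{lem:outer}, every remaining
entry lies in one of these two sets.

Push the exits of $K$ slightly inside, and cut along the tree. The rest of
$\Psi$ is drawn in a disc whose boundary is the tour followed by the arc of
$\Psi$. By Lemma~\ref{lem:terminal}, Observation~\ref{obs:tour} and (T1), the
relation $y\in\Sigma_T(b)$ is tame on this boundary.

Finally, sort the sinks by the left end of the arc, then by layer, then by the
tour. The sets of entries $L_{i+1}\cap\Psi$ are noncrossing, so (c) applies.
\qed
\end{proof}

\section{Proof of Lemma~\ref{lem:planar}}\label{sec:planar}
Unfold the digraph from a new source. The ends of each link lie in consecutive
layers. Splitting $j$ modulo $4$, it suffices to treat the dipaths in one pair
$L_j\cup L_{j+1}$. Reverse all arcs if $j$ is odd, and contract the earlier
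layers to a source $s$.

We obtain a set $B$ consisting of the vertices reachable from $s$, and a set
$A$ of vertices that reach $B$. The relevant $a_c$ lie in $A$ and the relevant
$b_c$ in $B$. Some links have only one end here. Fix a corner of $s$ on the
outer face.

\subsection{The Core and its Blocks}
We grow an $st$-graph $D$ from \emph{real} vertices and arcs of $B$, a new sink
$s^*$, and \emph{virtual} arcs. Initially it consists of two virtual arcs from
$s$ to $s^*$ enclosing $B$. Its real vertices are closed under in-neighbours in
$B$. They are divided into \emph{classes}, arranged in a tree with root
$\{s\}$. Certain sets closed under out-neighbours, called \emph{blocks}, are
set aside.

The \emph{content} of an inner face is the set of vertices of $B$ inside it
that lie in no block. We maintain two conditions for each face. Its top sends
no arc into its content, and every virtual arc on its boundary ends at its top.

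While some face has nonempty content, choose an arc $uv$ from its boundary into
its content as follows. The class of $u$ is the youngest possible, and no other
such arc lies between $uv$ and the top along a side. This choice is possible
because classes get younger along real dipaths. Let $C$ be the set of content
vertices that reach $v$.
\begin{enumerate}
\item Make $C$ a child of the class of $u$. Add $C$ and all arcs of $B$ into
$C$ to $D$.
\item Add a virtual arc from $v$ to the top of the face. Draw it next to $uv$
and the chosen side, so that it crosses no arc into the content.
\item Each new face with top $z\in C$ is bounded by real arcs. Call this region
a \emph{lune}. If $z$ sends arcs into it, the vertices reachable through those
arcs form a block with top $z$.
\end{enumerate}
The two conditions are maintained. At the end, the real part of $D$ is called
the \emph{core}. Below, ``inside'' always means strictly inside.
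\begin{enumerate}
\item[(i)] Lunes are nested or have disjoint interiors. By acyclicity, a block
lies inside its lune. It lies outside all later lunes, since it is attached to
its top, and that top lies outside every later lune nested in its own.
\item[(ii)] A core vertex inside a lune is younger than the boundary of the
lune and has no real dipath to it.
\item[(iii)] Each class is connected and adjacent to its parent. Each real arc
leads to the same class or to a descendant. Indeed, by induction, the classes
sending arcs into the content of a face lie on one root path. The descendants
of a class inside a lune are also inside it.
\item[(iv)] Each virtual arc not ending at $s^*$ lies inside a lune with the
same top.
\end{enumerate}

\begin{clm}\label{clm:trap}
If core vertices satisfy $y\to b$ in $D$ but not in $B$, then some lune has $y$
inside it and $b$ not inside it.
\end{clm}
\begin{proof}
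Take a dipath with the fewest virtual arcs, and apply (iv) to the first of
them. The earlier part of the path avoids the boundary of that lune, since
otherwise we could follow the boundary to the top. So $y$ is inside the lune.
No dipath of $D$ from the top enters the lune. \qed
\end{proof}

By (iii) and Claim~\ref{clm:trap}, $y\to b$ in the core if and only if $y\to b$
in $D$ and the class of $y$ is an ancestor of the class of $b$. By (iv), the
search trees of $D$, apart from $s^*$, are real; they are the trees $T_L,T_R$
of the core. Thus reachability in the core is the conjunction of three tame
relations, on the tours of $T_L$, of $T_R$ and of the class tree. For the last
tour we contract the classes in the plane.

\begin{clm}\label{clm:core}
Let $O$ be an acyclic digraph drawn in the faces of the core, with arcs into
the core. Let each $c$ have a source $a_c\in O$, a core vertex $b_c$, or both.
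When it has both, suppose that they are joined by a curve, and that these
curves cross neither each other nor the digraphs. Then $a_c\to b_{c'}$ is
simple.
\end{clm}
\begin{proof}
A \emph{hit} of $a\in O$ is the first core vertex of a dipath from $a$. Order
the core by age, breaking ties arbitrarily, and let $y(a)$ be the first hit of
$a$ in this order. We show that $a\to b$ if and only if
\begin{equation}\label{eq:core}
y(a)\to b,\quad\text{or some hit of $a$ is an ancestor of $b$ in $T_L$ or $T_R$.}
\end{equation}
Only necessity needs proof. Let $w$ be a hit with $w\to b$, and let $F$ be the
subgraph of core vertices that reach $b$. If $a$ lies in the outer face of $F$,
apply Lemma~\ref{lem:outer} to $F$.

Otherwise a dipath in $D$ from $y(a)$ to $s^*$ meets $F$, so $y(a)\to b$ in
$D$. Suppose that this fails in $B$, and take the lune of
Claim~\ref{clm:trap}. Then $a$ is inside it. Since $w$ is no older than $y(a)$,
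it is also inside. By (ii), $w$ does not reach $b$, a contradiction. This
proves (\ref{eq:core}).

The first condition in (\ref{eq:core}) is weakly simple by
Lemma~\ref{lem:tame}. For the second, fix $T\in\{T_L,T_R\}$. The digraph $O$
lies in the disc obtained by cutting the sphere along $T$, and its arcs into
the core are exits on the tour. Apply the dual of Lemma~\ref{lem:rows}. The
sets $\Sigma_L(a),\Sigma_R(a)$ give tame relations by (T1).

Let $I(a)$ have ends $\ell,r$. If $\ell\le b\le r$, we look for a suitable exit
in $[\ell,b]$ or in $[b,r]$. These are tame conditions on $(\ell,b)$ and on
$(r,b)$. If $b>r$, compare $b$ with the latest corner of any vertex hit through
$I(a)$. The case $b<\ell$ is symmetric. So the whole relation is weakly simple.

It remains to consider the elements $c$ with both ends. Move each $a_c$ along
its curve to the tour. The second condition is then tame by
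Lemma~\ref{lem:terminal} and (T1). For the first, note that dipaths from
sources $a$ to different vertices $y(a)$, chosen within $O$, are disjoint by
minimality. Contracting them turns the curves into edges $y(a_c)b_c$ of a plane
graph containing the core. By Observation~\ref{obs:tour} these pairs are sparse
on all three tours. Apply Lemma~\ref{lem:tame}. \qed
\end{proof}

\subsection{Combining the Blocks}
Apply the construction recursively to each block, with its top as the source.
This gives a tree of blocks whose root is $B$, with top $s$. For $b$ in a block
$\kappa$, let $\pi_\kappa(b)=b$ if $b$ is in the core of $\kappa$. Otherwise
let $\pi_\kappa(b)$ be the top of the child block containing $b$. Let
$O_\kappa$ be the set of vertices outside $\kappa$ that reach its core but not
its top. Define
\[
Q_\kappa=\{(c,c'):a_c\in O_\kappa,\ b_{c'}\in\kappa,\ a_c\to\pi_\kappa(b_{c'})\}.
\]
The link relation is the union of the $Q_\kappa$: take the smallest block that
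contains $b_{c'}$ and whose top is not reachable from $a_c$. Each $Q_\kappa$ is
simple by Claim~\ref{clm:core}. The required curve follows the link and then,
if necessary, a fixed out-tree of the child block back to its top.

Let $R_\mu$ be the union of $Q_\kappa$ over the children $\kappa$ of a block
$\mu$. We show that $R_\mu$ is simple. The set $O_\kappa$ lies inside the lune
of $\kappa$. By (i), the sets $\kappa\cup O_\kappa$ are disjoint for siblings.
So a link involves at most two children, one through each end. It suffices to
colour the children with boundedly many colours so that these two are coloured
differently when they are distinct. Each colour then contributes a union of
relations on disjoint sets.

First use three colours so that $\kappa$ and $\kappa'$ differ whenever the top
of $\kappa$ lies in $O_{\kappa'}$. This is possible because each $\kappa$
determines at most one $\kappa'$. Within one colour, the sets
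$\kappa\cup O_\kappa$ together with their tops are connected. They are disjoint
once shared tops are split between their lunes. The remaining conflicts
therefore form a minor of a planar graph, which is $5$-colourable.

Now attach each link as a leaf to the smallest block containing $b_c$. If $b_c$
is absent, use instead the first vertex in $B$ of a dipath from $a_c$. All
links involved in $R_\mu$ lie below $\mu$. If $c$ lies below a block at least
four levels under $\mu$, then $a_c$ is inside a lune contained in a grandchild
of $\mu$. In that case its row in $R_\mu$ is empty, and its column depends only
on that grandchild.

So, on the pairs with lowest common ancestor $\tau$, only the relations $R_\mu$
of $\tau$ and its three nearest ancestors matter. Lemma~\ref{lem:subst} applies
with $h=4$. Adding the simple relation $Q_B$ completes the proof. \qed

\section{Proof of Lemma~\ref{lem:disc}}
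We use the set-up of Section~\ref{sec:rows}. By Lemma~\ref{lem:planar}, we need
only cover the pairs with $a_c\to b_{c'}$ but $a_c\not\to_0b_{c'}$. The
\emph{parameters} of a sink $b$ are the two ends of $I(b)$ and its places in
$<_L$ and $<_R$. The parameters of a source are defined dually.

\begin{clm}\label{clm:bag}
Let $g(c)$ be a position for each link $c$. The pairs $(c,c')$ joined by a
dipath through $X_{g(c)}$ form a weakly simple relation. It is simple if the
pairs $(g(c),p(c))$ are sparse for each parameter $p(c)$ of $b_c$. Dually, this
holds for dipaths through $X_{g(c')}$ and the parameters of $a_c$.
\end{clm}
\begin{proof}
Fix the index of a vertex $z\in X_j$. Whether $a_c$ reaches this vertex of
$X_{g(c)}$ is a property of $c$ alone. So it suffices to express $z\to b$ by
properties of $b$ and tame relations between $j$ and single parameters of $b$.
Lemma~\ref{lem:tame} then applies.

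On a dipath from $z$ to $b$, take the first vertex $y$ with $y\to_0b$. It is an
entry. The cases $y\in\Sigma_T(b)$ are tame by Lemmas~\ref{lem:terminal}
and~\ref{lem:rows}. Otherwise $y$ lies in $I(b)$, with ends $\ell,r$. If
$\ell\le j\le r$, look for $y$ in $[\ell,j]$ or in $[j,r]$, using the group of
$\ell$ or of $r$ respectively.

If $j\notin[\ell,r]$, then the part of the path before $y$ avoids the dipaths
of $G_0$ from $\ell$ and $r$ to $b$. Hence the path meets $X_\ell\cup X_r$.
Test whether $z$ reaches a vertex of these bags that reaches $b$. \qed
\end{proof}
Links for which $g$ or a parameter is undefined are put into separate classes,
and the corresponding tests are omitted.

We first show that the link relation is weakly simple. Let $S$ be the set of
exits with $a_c\to_0x$, and $S'$ the set of entries with $y\to_0b_{c'}$. They
belong to disjoint connected subgraphs of $G_0$. So one of them avoids the
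interval spanned by the other. Suppose that $S'$ avoids $[\min S,\max S]$.
After its last vertex in $S$, a dipath to $b_{c'}$ must meet
$X_{\min S}\cup X_{\max S}$. The other case is dual, and Claim~\ref{clm:bag}
applies.

We may therefore classify the links and work within one class. By duality,
assume that $b_c\in L_{i(c)}$ and $a_c\in L_{i(c)+1}$, with $i(c)$ constant
modulo $4$. Write $\Psi(c)=\Psi(b_c)$ and $\Phi(c)=\Phi(b_c)$. We may assume
that $\Psi(c)$ has an arc, since otherwise $a_c$ reaches no port. Let $P$ be a
dipath from $a_c$ to $b_{c'}$.

\paragraph{Case 1: $P$ meets the gate of $\Psi(c)$.}
Let $g(c)$ be either end of the arc. We check the hypothesis of
Claim~\ref{clm:bag}. For the orders $<_T$ it holds because the arcs are nested
or disjoint.

Let $\ell(c)$ be the first entry of $I(b_c)$; the last is symmetric. Join
$\ell(c)$ to $g(c)$ by a dipath to $b_c$, followed by a curve in $\Psi(c)$. Take
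two links in the same layer with different faces $\Psi$. Their curves can meet
only in $L_{i-1}$ or at an end, and meeting in $L_{i-1}$ forces equal values of
$\ell$. For links in different layers, the deeper pair lies in the closure of
an arc that contains no end of the shallower pair. Thus the pairs
$(g(c),\ell(c))$ are noncrossing.

\medskip
In the remaining cases $P$ stays in $\Psi(c)$, so $i(c')\ge i(c)$.

\paragraph{Case 2: $i(c')>i(c)$.}
Then $P$ enters $\Phi(c')$ through its gate. Let $g(c)$ be an end of the arc of
$\Phi(c)$. The ends of $I(a_c)$ are ports of $H_{i(c)}$ in the closure of that
arc. So is the port by which $<_T$ first sorts $a_c$. Deeper arcs contain no
such ports. The pairs formed with $g(c)$ are therefore noncrossing, and the dual
of Claim~\ref{clm:bag} applies.

\paragraph{Case 3: $i(c')=i(c)$.}
Then $\Psi(c)=\Psi(c')$, so we may fix this face $\Psi$. Take $s,K,T_L,T_R$ as
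in Lemma~\ref{lem:rows}. The \emph{first} and \emph{last segments} of $P$ are
its maximal initial and final subpaths in $G_0$. The last segment starts at an
entry in $\Sigma_L(b_{c'})\cup\Sigma_R(b_{c'})$.

Suppose that the first segment avoids $K$. Move each $a_c$ along its link to
the tour. By Lemma~\ref{lem:terminal}, reaching an exit while avoiding $K$ is
then a tame relation on the tour followed by the arc. Compose it with
reachability between ports and with $\Sigma_T$. This gives a tame cover of
these pairs.

Now suppose that the first segment meets $K$. Let $M$ be the set of vertices of
$K$ that reach an exit in $G_0$. Together with $s$ and a new sink joined to its
exits, $M$ is an $st$-graph. Each link lies in one of its faces.

If the last segment avoids $M$, then after its last vertex in $M$ the path $P$
passes through the gate of the $M$-face of $c'$. The dual of
Claim~\ref{clm:bag} applies. For the ends of $I(a_c)$, the pairs are
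noncrossing by the curve argument of Case~1, with $M$ in place of $L_{i-1}$.
For $<_T$, note that the face of $H_{i(c)}$ containing $c$, if it has an arc,
has the same arc as its $M$-face.

Finally, suppose that both segments meet $M$. For a side of the $M$-face of
$c$, let $m(c)$ be the first vertex on that side reached from $a_c$ by a dipath
of $G_0$ that otherwise avoids $K$. For a side of the same face, let $m'(c)$ be
the last vertex with a dipath of $G_0$ to $b_c$ that otherwise avoids $M$.
There are four choices of sides. For one of them, $P$ gives a dipath from
$m=m(c)$ to $m'=m'(c')$ that lies in $\Psi$ and avoids its gate.

For a fixed choice, the defining dipaths of different vertices $m(c)$ are
disjoint, and so are those of different vertices $m'(c)$. The former lie
outside $K$ and the latter in $K\setminus M$, apart from their ends in $M$.
Contracting them turns the links into edges of a plane graph containing $M+s$.
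So the pairs $(m(c),m'(c))$ are sparse on both tours. It remains to cover the
pairs $(m,m')$ by tame subrelations of reachability.

The vertices $m,m'$ are incomparable in $G_0$. By symmetry, let $m'$ lie to the
right of $m$. For $v\in M$, let $r(v)$ be the rightmost exit that $v$ reaches
in $G_0$. The function $r$ is monotone in the finishing order of $T_L$, and so
it is sparse on that tour.

Consider the dipath after its last vertex reachable from $m$ in $G_0$. This
part starts at an exit no later than $r(m)$, and then avoids a dipath of $G_0$
from $s$ through $m$ to $r(m)$. It ends on the right of that dipath. Hence it
contains some $z\in X_{r(m)}$.

Next let $\Lambda$ be the $T_L$-path to $m'$, continued in $G_0$ to $r(m')$.
Since $r(m)\le r(m')$, the dipath from $z$ either meets $X_{r(m')}$ or first
meets $\Lambda$ from the left. In the latter case, acyclicity shows that it
meets $\Lambda$ no later than $m'$. No vertex of $M$ strictly to the left of
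$\Lambda$ reaches $m'$ in $G_0$. So this segment first enters $K$ at an
ancestor of $m'$ in $T_L$. Define $\Sigma_L(m')$ as for sinks. We have shown
that some $z\in X_{r(m)}$ satisfies $m\to z$ and
\[
z\to z'\to m'\text{ for some }z'\in X_{r(m')},
\quad\text{or}\quad
z\to y\text{ for some }y\in\Sigma_L(m').
\]
This condition implies $m\to m'$. It is tame on the tour of $T_L$ followed by
the arc, by Lemma~\ref{lem:terminal} and (T1). Lemma~\ref{lem:tame} completes
the proof. \qed

\section{Proof of Theorem~\ref{thm:almost}}
The pairs joined through a fixed vertex form a simple relation. So we may
delete the apices, and later any bounded number of further vertices. Likewise,
boundedly many links may be ignored.

Assume that there is a hole, that every hole has a vertex, and that the digraph
is connected. Unfold it from the set of all vortex vertices. The graph $G_0$
has a spanning forest rooted at the boundary vertices in which each root path
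meets each layer in one dipath. Add undirected auxiliary edges to make the
drawing cellular. Choose a spanning tree of the dual that avoids the forest and
the holes. By Euler's formula, boundedly many edges are left over. Cutting
along these edges and the root paths of their ends produces a disc. Call the
cut graph $Z$.

As before, it suffices to treat one pair $L_j\cup L_{j+1}$, with missing ends
of links added as pendant vertices. Call this digraph $G$. Ignore the boundedly
many links with an end on $Z$, and delete the bags at which $Z$ meets the
holes. The remaining stretches of the vortices are disjoint, and we concatenate
them.

We obtain a linked disc digraph $G'$ that maps homomorphically to $G$. The
copies of vertices of $Z$ form boundedly many disjoint dipaths $Q_1,Q_2,\dots$
along its boundary. Dipaths that lift to $G'$ are covered by
Lemma~\ref{lem:disc}.

Any other dipath begins with a lift ending on some $Q_i$, and ends with a lift
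starting on some $Q_j$. Fix $i$ and $j$. In $G'$, let $p(v)$ be the first
vertex of $Q_i$ reachable from $v$. Let $q(v)$ be the last vertex of $Q_j$ that
reaches $v$. Put $p(c)=p(a_c)$ and $q(c)=q(b_c)$. We must cover
\[
F=\{(c,c'):p(c)\to q(c')\text{ in }G\}.
\]
If $i=j$, acyclicity shows that these pairs are already joined in $G'$. So let
$i\ne j$. Number the vertices along each dipath. Then $F$ has the form
$\phi(p(c))\le q(c')$ with $\phi$ nondecreasing, so it is weakly simple. We may
restrict attention to links for which $\phi(p(c))$ and $q(c)$ are defined.

For each link take a dipath of $G'$ from $q(c)$ to $b_c$, the link, and a
dipath from $a_c$ to $p(c)$. Outgoing dipaths with different values of $p$ are
disjoint, and so are incoming dipaths with different values of $q$. Let $m$ be
as in Lemma~\ref{lem:cross}. Among any $m$ links with pairwise crossing pairs
$(q(c),p(c))$, an outgoing dipath therefore meets an incoming one. The common
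vertex $v$ satisfies
\begin{equation}\label{eq:vertex}
p(v)=p(c)\quad\text{and}\quad q(v)=q(c')
\end{equation}
for two of these links $c,c'$. There are two cases, according to the directions
of $Q_i$ and $Q_j$ along the boundary.

\paragraph{Case 1: pairs cross when $p$ increases and $q$ decreases.}
Suppose that there are $m^2$ pairwise crossing links. Apply (\ref{eq:vertex})
to $m$ consecutive groups of them. We get $m$ vertices with $p$ strictly
increasing and $q$ strictly decreasing. By Lemma~\ref{lem:cross}, two of the
dipaths from $q(v)$ through $v$ to $p(v)$ meet. Hence one of these vertices
reaches another in $G'$. But both $p$ and $q$ are nondecreasing along dipaths,
a contradiction. So the pairs $(p(c),q(c))$ are sparse, and $F$ is simple by
Claim~\ref{clm:compare}.

\paragraph{Case 2: pairs cross when both $p$ and $q$ increase.}
Assign to $c$ the interval with ends $q(c)$ and $\phi(p(c))-\frac12$. Suppose
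that $m^2$ of these intervals are disjoint. The corresponding pairs cross
pairwise. Applying (\ref{eq:vertex}) to consecutive groups gives vertices
$v_1,\dots,v_m$ whose intervals are disjoint and increasing. In particular,
$p(v_\alpha)\to q(v_\beta)$ in $G$ for $\alpha<\beta$. By
Lemma~\ref{lem:cross}, two of their dipaths meet. This gives
$q(v_\beta)\to p(v_\alpha)$, and hence a directed cycle in $G$.

The intervals can therefore be split into fewer than $m^2$ classes, each with a
common point. Split these further according to whether $\phi(p(c))\le q(c)$.
On each resulting class $F$ is constant, so $F$ is simple. \qed

\section{Proof of Theorem~\ref{thm:main}}
By the structure theorem of Robertson and Seymour \cite{RS}, the cover graph
has a tree decomposition with adhesion at most $k$ whose torsos are
$k$-almost-embeddable, where $k$ is bounded. Root the tree. Attach each element
$u$ as a leaf, with adhesion set $\{u\}$, to a node whose bag contains it. List
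the adhesion set between a node $c$ and its parent as $A_c^1,\dots,A_c^k$,
allowing repetitions. Empty adhesion sets contribute no comparabilities.

Let $u\ne v$, and let $c,c'$ be the children of their lowest common ancestor
$\tau$ that contain them. Then $u\le v$ if and only if, for some $i$ and $j$,
\begin{equation}\label{eq:three}
u\le A_c^i,\qquad A_c^i\le A_{c'}^j,\qquad A_{c'}^j\le v .
\end{equation}
We show that each of these three conditions is a simple relation on $(u,v)$.

Orient every edge of the torso of $\tau$ whose ends are comparable, and omit
the other edges. Reachability in this digraph is the order of $\poset$
restricted to the bag. For each child $c$, add a link $(a_c,b_c)$ with arcs
from $a_c$ to $A_c^i$ and from $A_c^j$ to $b_c$.

These two vertices are equal or adjacent in the torso, so the link can be drawn
next to the corresponding vertex or edge. If they lie in a bag of a vortex,
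repeat that bag and route the two arcs through new boundary vertices. Arcs at
apices need no drawing. The result is almost-embedded with bounded parameters.
By Theorem~\ref{thm:almost} and Lemma~\ref{lem:subst}, the middle condition of
(\ref{eq:three}) is simple.

For the first condition, order the leaves depth-first. Consider the leaves
below an initial segment of the children of a node $\tau$. For such a leaf $u$,
record which vertices of $A_\tau$, and which vertices of the adhesion set of
its own child, lie above $u$. Leaves with equal records have the same row and
the same column outside this set. Merging such leaves from the bottom up gives
a contraction sequence of bounded width, for the relation together with the
order. So the condition is tame by (T1), and simple by Lemma~\ref{lem:tame}.
The last condition is dual.

Thus the order of $\poset$ is simple. Replace functions and colours by linear
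orders as in Lemma~\ref{lem:subst}. Add one order and its reverse to recognize
the case $u=v$. This gives a Boolean realizer of bounded size. \qed

\subsection{Tightness of Theorem~\ref{thm:main}}
Let $\mathcal{C}$ be a class of graphs that is closed under topological minors
and excludes no minor. Then $\mathcal{C}$ contains every graph of maximum
degree $3$.

Given any poset, replace each element $u$ by a chain. The chain has one new
element below $u$ for each lower cover, and one above $u$ for each upper cover.
For each cover relation, join the two corresponding new elements. The result
contains the original poset, and its cover graph has maximum degree at most
$3$. Boolean dimension is monotone under subposets and unbounded in general
\cite{NP}. Together with Theorem~\ref{thm:main}, this gives the following.

\begin{corollary}
Let $\mathcal{C}$ be closed under topological minors. The posets with cover
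graphs in $\mathcal{C}$ have bounded Boolean dimension if and only if
$\mathcal{C}$ excludes some graph as a minor.
\end{corollary}

Our method does not decide whether, in these classes, ordinary dimension is
bounded in terms of the largest standard example. That question is raised in
\cite{PD2}.

\begin{thebibliography}{99}
\bibitem{ABC} A. Adiga, D. Bhowmick, L. S. Chandran. Boxicity and poset
dimension. arXiv:1003.2357, 2010.
\bibitem{PD1} H. S. Blake, J. Hodor, P. Micek, M. T. Seweryn, W. T. Trotter.
Planarity and dimension I. Preprint, 2025.
\bibitem{PD2} H. S. Blake, J. Hodor, P. Micek, M. T. Seweryn, W. T. Trotter.
Planarity and dimension II. arXiv:2607.09294, 2026.
\bibitem{BMT} H. S. Blake, P. Micek, W. T. Trotter. Boolean dimension and
dim-boundedness: planar cover graph with a zero. arXiv:2206.06942, 2022,
revised 2026.
\bibitem{BBGT} \'E. Bonnet, R. Bourneuf, C. Geniet, S. Thomass\'e. Factoring
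pattern-free permutations into separable ones. SODA 2024.
\bibitem{TW4} \'E. Bonnet, U. Giocanti, P. Ossona de Mendez, P. Simon,
S. Thomass\'e, S. Toru\'nczyk. Twin-width IV: ordered graphs and matrices.
J. ACM 71, 2024.
\bibitem{TW1} \'E. Bonnet, E. J. Kim, S. Thomass\'e, R. Watrigant. Twin-width
I: tractable FO model checking. J. ACM 69, 2022.
\bibitem{Davies} J. Davies. Improved bounds for colouring circle graphs. Proc.
Amer. Math. Soc. 150, 2022.
\bibitem{DM} B. Dushnik, E. W. Miller. Partially ordered sets. Amer. J. Math.
63, 1941.
\bibitem{FMM} S. Felsner, T. M\'esz\'aros, P. Micek. Boolean dimension and
tree-width. Combinatorica 40, 2020.
\bibitem{GM} S. Guillemot, D. Marx. Finding small patterns in permutations in
linear time. SODA 2014.
\bibitem{HRT} J. Holm, E. Rotenberg, M. Thorup. Planar reachability in linear
space and constant time. FOCS 2015.
\bibitem{JW} G. Joret, D. R. Wood. Complete graph minors and the graph minor
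structure theorem. J. Combin. Theory Ser. B 103, 2013.
\bibitem{Kameda} T. Kameda. On the vector representation of the reachability in
planar directed graphs. Inform. Process. Lett. 3, 1975.
\bibitem{Kelly} D. Kelly. On the dimension of partially ordered sets. Discrete
Math. 35, 1981.
\bibitem{MT} A. Marcus, G. Tardos. Excluded permutation matrices and the
Stanley--Wilf conjecture. J. Combin. Theory Ser. A 107, 2004.
\bibitem{MMT} T. M\'esz\'aros, P. Micek, W. T. Trotter. Boolean dimension,
components and blocks. Order 37, 2020.
\bibitem{NP} J. Ne\v{s}et\v{r}il, P. Pudl\'ak. A note on Boolean dimension of
posets. In: Irregularities of Partitions, Springer, 1989.
\bibitem{RS} N. Robertson, P. D. Seymour. Graph minors XVI. Excluding a
non-planar graph. J. Combin. Theory Ser. B 89, 2003.
\bibitem{ST} N. Streib, W. T. Trotter. Dimension and height for posets with
planar cover graphs. European J. Combin. 35, 2014.
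\bibitem{Thorup} M. Thorup. Compact oracles for reachability and approximate
distances in planar digraphs. J. ACM 51, 2004.
\end{thebibliography}
\end{document}
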